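\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\sB}{\mathsf B}
\newcommand{\sS}{\mathsf S}
\newcommand{\sM}{\mathsf M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bint}{\fint_{\partial}}
\DeclareMathOperator{\per}{Per}
\DeclareMathOperator{\dive}{div}
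\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Striped minimizers of isotropic isoperimetric problems\\ for all integrable power laws and all large boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the competition between the Euclidean perimeter and a radial repulsive kernel decaying like $|\zeta|^{-p}$, in a periodic box of any dimension $d$. Daneri and Runa proved that minimizers are stripes when $p\ge d+3$ and the surface tension is close to its critical value, with a threshold that depends on the box.

We prove that minimizers are equally spaced stripes for every $p>d$, with a threshold independent of the box, as soon as the box is larger than a fixed multiple of the optimal stripe width. No commensurability is assumed. For $p\ge d+3$ the result holds in every box, again with a uniform threshold. For the truncated power law this remains true slightly below $d+3$.

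The main step is a sharp comparison between the costs of compressing and of bending a family of layers.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the following functionals. Let $d\ge1$ and $J,L>0$. For a set $E\subset\R^d$ which is $L$-periodic in each coordinate, put
\begin{equation}\label{eq:F}
\Fcal_J(E,L)=\frac1{L^d}\Biggl[J\per(E;[0,L)^d)-\int_{[0,L)^d}\int_{\R^d}|\chi_E(x+\zeta)-\chi_E(x)|K(\zeta)\dd\zeta\dd x\Biggr].
\end{equation}
We call $K$ \emph{admissible with exponent $p>d$} if it is nonnegative, radial, integrable, smooth outside some ball, and
\begin{equation}\label{eq:K}
\lim_{r\to\infty}r^l\frac{\mathrm d^l}{\mathrm dr^l}\bigl(r^pK(r)-1\bigr)=0\qquad\text{for all }l\ge0 .
\end{equation}
Examples are $(1+|\zeta|)^{-p}$, $(1+|\zeta|^2)^{-p/2}$ and the \emph{model kernel} $\max(1,|\zeta|)^{-p}$ used in \cite{DR}.

Energies of this type describe modulated phases in many physical systems \cite{SA}. The case $d=2$, $p=3$ is the dipolar interaction in a thin film (see \cite{MS}). Minimizers are expected to be periodic stripes when $J$ approaches from below the critical value
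\[
J_c=\int_{\R^d}|\zeta_1|K(\zeta)\dd\zeta\in(0,+\infty].
\]
This value is finite exactly when $p>d+1$. For $p\le d+1$ the regime in question is that of large $J$.

In one dimension periodicity can be obtained by reflection positivity \cite{GLL}. In higher dimension, stripes were first obtained for interactions with a discrete symmetry group, on the lattice in \cite{GS} and in the continuum in \cite{GR,DRarma}. For the anisotropic continuum model, boxes which do not fit the optimal period were treated in \cite{DRsns}.

For the isotropic functional \eqref{eq:F} the closest result is that of Daneri and Runa \cite[Theorem 1.1]{DR}. Let $\tau=J_c-J$ and measure lengths in units of $\tau^{-1/(p-d-1)}$. They show that for $p\ge d+3$ and each rescaled box size $\ell$ there is $\hat\tau(\ell)>0$ such that minimizers are stripes for $\tau<\hat\tau(\ell)$. Their argument uses the fact that curved interfaces have infinite energy in the limit $\tau\to0$, which is false for $p<d+3$.

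More recently, Reggiani proved that stripes minimize the isotropic Ohta--Kawasaki and Yukawa energies, first for $d\le7$ \cite{R1} and then, by a calibration, in all dimensions \cite{R2}. Both results require a box in which the optimal stripes fit exactly. His lower bound extends by integration to positive superpositions of Yukawa kernels. The model kernel is not such a superposition, since it is not analytic away from the origin.

\medskip
To state our result we need some notation. By \emph{stripes of wave number $\kappa>0$} we mean a set $\{x:\cos(k\cdot x+t)>0\}$ with $|k|=\kappa$. Its layers have width $\pi/\kappa$. The sets $\emptyset$ and $\R^d$ are counted as stripes of wave number $0$. Let $f_J(\kappa)$ be the energy \eqref{eq:F} of stripes of wave number $\kappa$. The wave numbers of $L$-periodic stripes form the set
\[
\Sigma_L=\bigl\{|k|:\ k\in\tfrac{2\pi}L\Z^d\bigr\}.
\]

\begin{theorem}\label{thm:main}
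Let $d\ge1$ and let $K$ be admissible with exponent $p>d$. There exist $J_0\in(0,J_c)$ and $N_0>0$, depending only on $d$ and $K$, such that the following holds for all $J\in(J_0,J_c)$. The function $f_J$ has a unique minimum point $\kappa^*=\pi/h^*>0$. The minimizers of $\Fcal_J(\cdot,L)$ are exactly the $L$-periodic stripes whose wave number minimizes $f_J$ over $\Sigma_L$, in each of these cases:
\begin{enumerate}[label=(\alph*)]
\item $L\ge N_0h^*$;
\item $\kappa^*\in\Sigma_L$;
\item $L>0$ is arbitrary, and $p\ge d+3$ or $d=1$;
\item $L>0$ is arbitrary, $K$ is the model kernel and $p>d+3-\epsilon_d$, where $\epsilon_d>0$ is a dimensional constant.
\end{enumerate}
\end{theorem}

For $p>d+1$ one has $h^*\asymp\tau^{-1/(p-d-1)}$. In the variables of \cite{DR}, therefore, a single $\hat\tau$ works for all $\ell\ge\ell_0$ when $p>d+1$, and for all $\ell>0$ when $p\ge d+3$. The range $p>d$ cannot be enlarged, since for $p\le d$ the nonlocal term is infinite on nontrivial periodic sets. Oblique stripes have to be allowed in the conclusion, also in that of \cite{DR}: by (b), for $d\ge2$ and $L=2\sqrt2\,h^*$ all minimizers are diagonal.

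One case remains open, namely incommensurate boxes with $L<N_0h^*$ when $p<d+3$ and (c), (d) do not apply. The constants $J_0$, $N_0$, $\epsilon_d$ come from arguments by contradiction and are not explicit.

An intermediate step is the following comparison at fixed perimeter, valid in every box. Define the wave number of a general set by $\kappa(E)=\pi L^{-d}\per(E;[0,L)^d)$.

\begin{theorem}\label{thm:fixed}
Let $d\ge 1$ and let $K$ be admissible. There is $\kappa_0>0$ such that, for all $J,L>0$, every $L$-periodic set with $\kappa(E)\le\kappa_0$ satisfies $\Fcal_J(E,L)\ge f_J(\kappa(E))$. Equality holds only for stripes.
\end{theorem}

Theorem~\ref{thm:fixed} is far from implying Theorem~\ref{thm:main}. Suppose that $\kappa^*$ lies between two consecutive elements $\kappa^-<\kappa^+$ of $\Sigma_L$. Stripes of wave number $\kappa^-$ can then approach the optimal perimeter by undulating, as in the Helfrich--Hurault instability of smectics \cite{dGP}. When $p<d+3$ the gain and the cost of an undulation can be of the same order, so the constants matter. We show that a set with $\kappa(E)\in(\kappa^-,\kappa^+)$ must contain a definite amount of compression or bending, because the Laplacian on the torus has a spectral gap. We then prove that compression costs at least as much as is gained, that bending costs more, and that some bending is unavoidable. No regularity theory for minimizers is used, and so there is no restriction on the dimension.

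\subsection{Plan of the paper}
Section~\ref{sec:prel} fixes the notation. In Section~\ref{sec:cal} we derive a variant of Reggiani's identity for the Yukawa energy. Section~\ref{sec:1D} collects the estimates on the kernel and on the energy of stripes. In Section~\ref{sec:rig} we turn the identity into a rigidity estimate which is uniform in $L$, and we prove Theorem~\ref{thm:fixed}. Sections~\ref{sec:large} and~\ref{sec:small} treat incommensurate boxes containing many and few layers respectively. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. An elementary inequality is checked in the Appendix.

\section{Notation and preliminaries}\label{sec:prel}

We refer to \cite{AFP} for sets of finite perimeter. Given an $L$-periodic set $E$ of locally finite perimeter, let $u=2\chi_E-1$, $\nabla u=\nu|\nabla u|$ and $\kappa=\kappa(E)$. For periodic $f$ we write
\[
\fint f=\frac1{L^d}\int_{[0,L)^d}f\dd x,\qquad \bint f=\frac1{L^d}\int_{[0,L)^d}f\dd|\nabla u| ,
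\]
so that $\bint1=2\kappa/\pi$. Norms of periodic functions are taken with respect to $\fint$, and $\|\cdot\|$ is the $L^2$ norm. We expand $f=\sum_k\hat f_ke^{\ii k\cdot x}$ over the lattice $\frac{2\pi}L\Z^d$. Radial functions are identified with their profiles. We fix a smooth radial cutoff $0\le\chi_0\le1$ which equals $1$ on $B_1$ and is supported in $B_2$.

For a bounded function $N$ on $[0,\infty)$ let
\[
\Lcal(N)=\sum_kN(|k|)|\hat u_k|^2-\sum_{l\ge1\text{ odd}}\frac8{\pi^2l^2}N(l\kappa).
\]
The second sum is the value of the first on stripes of wave number $\kappa$. Since $|u(x+\zeta)-u(x)|=1-u(x+\zeta)u(x)$, we have
\begin{equation}\label{eq:Fourier}
\Fcal_J(E,L)=\frac{J\kappa}\pi-\frac12\hat K(0)+\frac12\sum_k\hat K(k)|\hat u_k|^2=f_J(\kappa)+\frac12\Lcal(\hat K).
\end{equation}
The defect in the translation inequality, used also in \cite{GR,R1}, is
\[
R(\zeta)=\bint|\zeta\cdot\nu|-\fint|u(\cdot+\zeta)-u|\ge0 .
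\]
The triangle inequality gives $R(2\zeta)\ge2R(\zeta)$. For stripes, $R$ vanishes on $B_{\pi/\kappa}$. Consequently
\begin{equation}\label{eq:LR}
\Lcal(\hat G)=\int GR\dd\zeta\qquad\text{for radial $G\in L^1$ supported in $\overline B_{\pi/\kappa}$.}
\end{equation}

We say that $E$ is \emph{normalized} if $\kappa(E)=1$. Every nontrivial set has a normalized dilate. Let $G_m(\zeta)=m^dG_1(m\zeta)>0$ be the Yukawa kernel, $\hat G_m(k)=m^2/(m^2+|k|^2)$. The quantities
\[
D_m=\Lcal(\hat G_m),\qquad \Dcal=\int_1^2D_m\dd m
\]
are always computed on the normalized dilate of $E$. With $Q=4d+10$ we set
\[
\|N\|_*=\sup_{k\ge0}|N(k)|+\max_{0\le l\le2}\ \sup_{k\ge1/2}k^Q|N^{(l)}(k)| .
\]

We use the Paley--Wiener--Schwartz theorem in this form. If $N$ is even, entire, of exponential type $t$ and bounded on $\R$, then $N(|\nabla|)$ is the convolution with a distribution supported in $\overline B_t$.

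Constants implicit in $\lesssim$ and $O(\cdot)$ never depend on $E$ or $L$. They may depend on $d$, on the kernel and on $m$, and they are uniform for $m\in[1,2]$. Along a sequence they are independent of the index $j$, which we often omit.

\section{A calibration identity}\label{sec:cal}

In this section $E$ is normalized and $m>0$ is fixed. Put
\begin{gather*}
a=\frac{m\pi}2,\qquad c=\frac1{\cosh a},\qquad q_0=\tanh a,\\
v=G_m*u,\qquad w=1-uv,\qquad q=\frac{|\nabla v|}m,\qquad W=\sqrt{c^2+q^2},\qquad\mu=\frac q{mW}.
\end{gather*}
Define $\theta\ge0$ by $q=c\sinh m\theta$, so that $W=c\cosh m\theta$. For stripes, $\theta$ is the distance from the middle of the layer, $w=W$, and $\fint w=q_0/a$.

The function $v$ belongs to $W^{2,r}$ for all $r<\infty$, and $|v|<1$, $q\le1$. Since $\Delta v=-m^2uw\ne0$, we have $q>0$ almost everywhere. Let $n=\nabla v/|\nabla v|$, defined as an arbitrary unit vector where $q=0$. Write $\nabla n=A+b\otimes n$, with $A$ symmetric, $An=0$ and $b\perp n$. Let $H=\tr A=\dive n$ and $T=Hn-b$. Then
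\begin{gather}
\nabla q=-muw\,n-qT,\qquad \nabla\theta=-\frac wW\,un-\mu T,\label{eq:grad}\\
\dive(fT)=T\cdot\nabla f+f\,(H^2-|A|^2)\qquad\text{whenever }f/q^2\in H^1 .\label{eq:null}
\end{gather}
Indeed, $m^2q^2T=\Delta v\,\nabla v-\nabla^2v\,\nabla v$, which is \eqref{eq:grad}. This field has distributional divergence $(\Delta v)^2-|\nabla^2v|^2$, which is \eqref{eq:null} for $f=q^2$. The general case follows from the product rule.

Given $q_1\ge q_0$, define three functions of $q\in[0,q_1]$ by
\[
\Phi=2q-qW-c^2m\theta,\qquad \Gamma=\tfrac12(q^2-c^2m^2\theta^2),\qquad V=W .
\]
For $q>q_1$ let $\Phi=\Phi(q_1)$ and $V=1$, and extend $\Gamma$ continuously with $\Gamma'=\Phi(q_1)$. In both ranges
\begin{equation}\label{eq:Phi}
\Phi'=2(1-V),\qquad \Phi-q\Phi'=V\Gamma' .
\end{equation}
Thus $\Phi$ is maximal at $q_0$, where $\Phi(q_0)=q_0-ac^2$. Let $\Lambda=q\Gamma'-\Gamma-\frac14\Gamma'^2$. For $q\le q_1$, with $y=m\theta$,
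\begin{equation}\label{eq:Lambda}
\Gamma'=q-\frac{c^2y}W,\qquad \Lambda=\frac{c^2}4\Bigl(\sinh^2y-\frac{y^2}{\cosh^2y}+2y(y-\tanh y)\Bigr).
\end{equation}
For $q>q_1$ the function $\Lambda$ is constant, and the constant is $\Lambda(q_0)>0$ if $q_1=q_0$. Hence, if $q_1$ is close enough to $q_0$, then $\Phi>0$ on $(0,1]$ and $\Lambda,\Gamma,q\Gamma'\asymp q^4$ on $[0,1]$.

The construction behind the next identity is due to Reggiani \cite[Section 4]{R2}, who calibrates the perimeter with a field $\Phi(q)n$ saturating at $q_0$. We need to let it saturate later, in order to control $q-q_0$ on the interface from both sides, so we give the computation.

\begin{proposition}\label{prop:cal}
With $Z=w-V+\Gamma'uH/(2m)$, one has
\begin{equation}\label{eq:cal}
D_m=\frac1m\bint\bigl(\Phi(q_0)-\Phi\,n\cdot\nu\bigr)+\fint\Bigl[Z^2+W^2-V^2+\frac{\Lambda H^2+\Gamma|A|^2+q\Gamma'|b|^2}{m^2}\Bigr].
\end{equation}
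\end{proposition}

\begin{proof}
Since $\frac1m\bint1=1/a$, we have $D_m=q_0/a-\fint w=\frac1m\bint\Phi(q_0)-\fint(w-c^2)$. By \eqref{eq:grad} and \eqref{eq:Phi},
\[
\frac1m\bint\Phi\,n\cdot\nu=-\frac1m\fint u\dive(\Phi n)=\fint\Bigl[2(1-V)w+\frac{(w-V)\Gamma'uH}m-\frac{w\Gamma'uH}m\Bigr].
\]
Integrating \eqref{eq:null} with $f=\Gamma(q)$ gives
\[
-m\fint w\Gamma'uH=\fint\bigl[(q\Gamma'-\Gamma)H^2+\Gamma|A|^2+q\Gamma'|b|^2\bigr].
\]
Testing the equation for $v$ with $v$ gives $\fint w=\fint(w^2+q^2)$. Therefore
\[
\fint\bigl[2(1-V)w-w+c^2\bigr]=\fint\bigl[(w-V)^2+W^2-V^2\bigr].
\]
Combining these relations and completing the square proves \eqref{eq:cal}.
\end{proof}

We use \eqref{eq:cal} once with $q_1=q_0$ and once with a value $q_1>q_0$ close to $q_0$. The latter is fixed from now on. All terms are nonnegative, and we obtain
\begin{equation}\label{eq:coer}
\Ccal_m+\|w-W\|^2+\fint(W-1)_++\bint\bigl(|q-q_0|^2+|n-\nu|^2\bigr)\lesssim D_m,
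\end{equation}
where $\Ccal_m:=\fint q^4|\nabla n|^2$ measures the bending. If $g$ is smooth and odd, then $g(\theta)n$ is a smooth function of $\nabla v$, and
\begin{equation}\label{eq:div}
\dive(g(\theta)n)=-g'\frac wW\,u+(g-\mu g')H,\qquad |g-\mu g'|\lesssim q^3 .
\end{equation}
We set $U=u\cos\theta$ and $X=\sin\theta\,n$. For the stripes $\{\cos x_1>0\}$ these are $\cos x_1$ and its gradient.

\begin{lemma}\label{lem:UX}
There is a bi-Lipschitz function $\Psi$ on $[-1,1]$ such that $\Psi(G_m*\sign\cos x_1)=\cos x_1$ and such that $\varphi=\Psi(v)$ satisfies
\begin{gather}
\|\varphi-U\|+\|\nabla\varphi-X\|+\|\dive X+U\|\lesssim\sqrt{D_m},\label{eq:UX}\\
\|\curl X\|+\|X_i\nabla X_j-X_j\nabla X_i\|\lesssim\sqrt{\Ccal_m}.\label{eq:curl}
\end{gather}
Moreover, for every continuous $f\in H^1$,
\begin{equation}\label{eq:trace}
\bint f^2\lesssim\|f\|_{H^1}^2+\|f\|_\infty^2D_m,\qquad\text{and}\qquad\bint v^2\lesssim D_m .
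\end{equation}
\end{lemma}

\begin{proof}
The function $\Psi_0(t)=\cos\bigl(m^{-1}\operatorname{arcosh}\frac{1-t}c\bigr)$ extends analytically to $t<1+c$. It vanishes at $0$ and has positive derivative on $[0,1]$. Let $\Psi$ be the odd extension of $\Psi_0|_{[0,1]}$. Then
\[
\varphi=u\Psi(1-w),\quad \nabla\varphi=\Psi'(1-w)\nabla v,\quad U=u\Psi_0(1-W),\quad X=\Psi_0'(1-W)\nabla v .
\]
Hence $|\varphi-U|+|\nabla\varphi-X|\lesssim|w-W|+(W-1)_+$. With \eqref{eq:coer} and \eqref{eq:div}, this proves \eqref{eq:UX}. By \eqref{eq:grad}, $|\curl X|\lesssim|\sin\theta-\mu\cos\theta||b|\lesssim q^3|b|$. Also $|X_i\nabla X_j-X_j\nabla X_i|\lesssim\sin^2\theta\,|\nabla n|$. This proves \eqref{eq:curl}.

For \eqref{eq:trace} we use $1\le2X\cdot\nu+|X-\nu|^2$ and $\bint|X-\nu|^2\lesssim D_m$. The first bound follows from $\bint f^2X\cdot\nu=-\fint u\dive(f^2X)$ and \eqref{eq:UX}. For the second, write $(w-W)^2=F_0-uF_1$ with $F_0=(1-W)^2+v^2$ and $F_1=2v(1-W)$. Since $\fint\dive(F_1X)=0$,
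\[
\bint F_0X\cdot\nu=-\fint u\bigl[(w-W)^2\dive X-2(w-W)X\cdot(u\nabla v+\nabla W)\bigr].
\]
By \eqref{eq:grad}, $u\nabla v+\nabla W=mq(1-w/W)un-q^2T/W$. So the right-hand side is $O(D_m)$, and $\bint F_0\lesssim D_m$.
\end{proof}

\section{One dimensional estimates}\label{sec:1D}

By homogeneity there is a positive multiple $\varpi$ of the measure $m^{p-d-1}\dd m$ such that
\[
|\zeta|^{-p}=\int_0^\infty G_m(\zeta)\,\varpi(\mathrm dm).
\]
We define the \emph{compression} and \emph{bending moduli}
\begin{equation}\label{eq:moduli}
\sB_m=ac^2q_0,\qquad \sS_m=\frac{4\bar\Lambda}{m^2},\qquad\text{where }\bar\Lambda=\frac2\pi\int_0^{\pi/2}\Lambda\dd\theta ,
\end{equation}
and we put $\sB=\int_0^\infty\sB_m\,\varpi(\mathrm dm)\in(0,\infty)$. The following inequality is proved in the Appendix.

\begin{lemma}\label{lem:moduli}
For every $p>d$ one has $\int_0^\infty\sS_m\,\varpi(\mathrm dm)>\sB$.
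\end{lemma}

To treat all cases of Theorem~\ref{thm:main} together, we call $(K_j,p_j)$ a \emph{kernel sequence} in two situations. Either $K_j=K$ is a fixed admissible kernel and $p_j=p$, or $K_j$ is the model kernel with exponent $p_j\to p>d$. We write $s_j=p_j-d$.

\begin{lemma}\label{lem:split}
Let $(K_j,p_j)$ be a kernel sequence, and let $\kappa_j\to0$ and $r_j\to\infty$ with $\kappa_jr_j\to0$. For each $M\ge2$ there is a decomposition into radial integrable kernels
\[
\tilde K_j(\zeta):=\kappa_j^{-p_j}K_j(\zeta/\kappa_j)=K^M+K_j^{\rm in}+K_j^{\rm out},\qquad K^M=\int_{1/M}^MG_m\,\varpi(\mathrm dm),
\]
such that $\eta_M:=\limsup_j\|\hat K_j^{\rm out}\|_*$ tends to $0$ as $M\to\infty$. The kernel $K^{\rm in}_j$ is supported in $B_2$, and there are $c_M,C_M>0$ such that, for large $j$,
\[
K_j^{\rm in}\ge c_M|\zeta|^{-p_j}\chi_{\{\kappa_jr_j\le|\zeta|\le1\}}-C_M|\zeta|^{1-d}\chi_{\{|\zeta|<\kappa_jr_j\}} .
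\]
\end{lemma}

\begin{proof}
Take $K^{\rm in}_j=\chi_0(\tilde K_j-K^M)$ and $K^{\rm out}_j=(1-\chi_0)(\tilde K_j-K^M)$. On $B_2$ we have $K^M\le C_M|\zeta|^{1-d}$ and $\sup|\zeta|^pK^M<1$. Also $|\zeta|^{p_j}\tilde K_j\to1$ uniformly on $\{|\zeta|\ge\kappa_jr_j\}$. This gives the lower bound.

For radial $G$ one has $\|\hat G\|_*\lesssim\|G\|_{L^1}+\sum_{l\le2}\|\partial_1^Q(\zeta_1^lG)\|_{L^1}$. By \eqref{eq:K}, $K_j^{\rm out}$ converges in these norms to $(1-\chi_0)(|\zeta|^{-p}-K^M)$. The limit tends to $0$ as $M\to\infty$ by dominated convergence, because $\int_0^\infty|\nabla^lG_m(\zeta)|\,\varpi(\mathrm dm)\lesssim|\zeta|^{-p-l}$.
\end{proof}

\begin{lemma}\label{lem:convex}
Let $f_j$ be the stripe energy of the $j$-th kernel of a kernel sequence, for any value of $J$. If $0<\kappa_j\to0$, then $f_j$ is $C^2$ near $\kappa_j$ for large $j$, and $f_j''(\kappa_j)=(\sB+o(1))\kappa_j^{s_j-2}$.
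\end{lemma}

\begin{proof}
Let $y_G(t)=\sum_{l\text{ odd}}8(\pi l)^{-2}\hat G(lt)$. By \eqref{eq:Fourier}, $f_j(t\kappa_j)-\frac12\kappa_j^{s_j}y_{\tilde K_j}(t)$ is affine in $t$. We have $y_{G_m}(t)=1-\frac ta\tanh\frac at$, so $y_{G_m}''(1)=2\sB_m$. The function $y_{K_j^{\rm in}}$ is affine for $t\le\pi/2$, since $R=0$ on $B_2$ for such stripes. Finally $|y''_{K_j^{\rm out}}(1)|\lesssim\|\hat K_j^{\rm out}\|_*$. Let $j\to\infty$ and then $M\to\infty$.
\end{proof}

\begin{lemma}\label{lem:apriori}
Let $K$ be admissible and $\ell>0$. There is $J_1<J_c$ such that, for $J>J_1$, every nontrivial set with $\Fcal_J(E,L)\le0$ satisfies $\min\{L,1/\kappa(E)\}\ge\ell$.
\end{lemma}

\begin{proof}
Let $c_d|\zeta|$ be the spherical mean of $|\zeta_1|$. The spherical mean of $\fint|\chi_E(\cdot+\zeta)-\chi_E|$ is at most $\frac\kappa\pi\min\{c_d|\zeta|,\pi/\kappa,\sqrt dL\}$, where the last bound comes from reducing $\zeta$ modulo $L\Z^d$. Hence $J_1=\int K\min\{c_d|\zeta|,(\pi+\sqrt d)\ell\}\dd\zeta$ has the required property.
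\end{proof}

\section{A rigidity result}\label{sec:rig}

The goal of this section is Theorem~\ref{thm:fixed} in a quantitative form. There are three steps.
\begin{enumerate}[label=(\roman*)]
\item We show that the first harmonic of $u$ is locally a plane wave, up to an error $O(\sqrt{D_m})$ in $L^2$.
\item We deduce that $\Lcal(N)=O(\Dcal)$ for every smooth, rapidly decaying $N$. The point is that no term of order $\sqrt\Dcal$ appears.
\item We use this bound to absorb the errors in Lemma~\ref{lem:split}.
\end{enumerate}

\subsection{(i) Approximation by plane waves}

Let $E$ be normalized. Fix a smooth radial $\Pi$, supported in $\{1/2\le|k|\le2\}$ and equal to $1$ near $|k|=1$. For unit vectors $e$ define
\[
\psi=\frac\pi4\Pi(|\nabla|)u,\qquad P=\nabla\psi\otimes\nabla\psi-\psi\nabla^2\psi,\qquad \Theta_e=\psi-\ii\,\partial_e\psi .
\]
All derivatives of $\psi$ are bounded independently of $E$ and $L$. Let $\rho$ be the vector with entries
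\[
\Delta\psi+\psi,\quad|\nabla\psi|^2+\psi^2-1,\quad P\nabla\psi-\nabla\psi,\quad\nabla^2\psi+\psi P,\quad P^2-P,\quad\nabla P .
\]
It vanishes if $\psi$ is a plane wave $\cos(e\cdot x+t)$.

The following converse holds for any $\psi$ with bounded derivatives and spectrum in $\overline B_2$. First,
\begin{equation}\label{eq:Theta}
\nabla\Theta_e-\ii e\,\Theta_e=(P-e\otimes e)(\nabla\psi+\ii\psi e)+O(|\rho|).
\end{equation}
Since $P$ is symmetric and $\tr P=1+O(|\rho|)$, there is a measurable unit field $e_x$ with $|P(x)-e_x\otimes e_x|\lesssim|\rho(x)|$. Then $\Theta_{e_x}(x)=e^{\ii t_x}+O(|\rho(x)|)$ for some $t_x\in\R$. Put $\psi_x(y)=\cos(e_x\cdot y+t_x)$. Integrating \eqref{eq:Theta} along a segment gives
\begin{multline}\label{eq:wave}
|\psi(x+y)-\psi_x(y)|\lesssim(1+|y|)|\rho(x)|\\
+|y|\int_0^1\bigl(|P(x+ty)-P(x)|+|\rho(x+ty)|\bigr)\dd t .
\end{multline}
Let $\omega(x)=\|\rho\|_{H^d(B_5(x))}$. This function is bounded and Lipschitz. Since $\rho$ has bounded spectrum, $\|\omega\|_{H^1}\lesssim\|\rho\|$. By \eqref{eq:wave} and the Sobolev embedding,
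\begin{equation}\label{eq:local}
|\nabla\psi(x)-\nabla\psi_x(0)|+\sup_{|y|\le4}|\psi(x+y)-\psi_x(y)|\lesssim\omega(x).
\end{equation}

\begin{proposition}\label{prop:rig}
For every $m>0$ and every normalized $E$,
\begin{gather}
\|\rho\|+\|\psi-\varphi\|_{H^1}+\|\nabla\psi-X\|_{H^1}\lesssim\sqrt{D_m},\label{eq:rig1}\\
\sum_k\frac{\cos^2(\pi|k|/2)}{(1+|k|)^{4}}|\hat u_k|^2\lesssim D_m,\label{eq:rig2}\\
\bint\bigl(\omega^2+\psi^2+|\nabla\psi-\nu|^2\bigr)\lesssim D_m,\label{eq:rig3}\\
\|P(\cdot+y)-P\|\lesssim\sqrt{D_m}+|y|\sqrt{\Ccal_m}\qquad\text{for all }y\in\R^d.\label{eq:rig4}
\end{gather}
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first prove \eqref{eq:rig1} with $\tilde\psi=\Pi(|\nabla|)\varphi$ in place of $\psi$. By \eqref{eq:UX}, $\Delta\varphi+\varphi=O(\sqrt{D_m})$ in $H^{-1}$. Hence $\|\varphi-\tilde\psi\|_{H^1}+\|\Delta\tilde\psi+\tilde\psi\|\lesssim\sqrt{D_m}$. The field $X-\nabla\tilde\psi$, its divergence and its curl are then $O(\sqrt{D_m})$ in $L^2$. So this field is $O(\sqrt{D_m})$ in $H^1$.

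Write $g=\nabla\tilde\psi$ and $\sM=\nabla^2\tilde\psi$, and in this step form $P$ from $\tilde\psi$. For polynomials $F,F'$ in $\tilde\psi$ and its derivatives, write $F\approx F'$ if $\|F-F'\|\lesssim\sqrt{D_m}$. Such polynomials are bounded and have bounded spectrum, so these relations may be multiplied and differentiated. From $|X|^2+U^2=1$ and \eqref{eq:curl} we get
\[
|g|^2+\tilde\psi^2\approx1,\qquad g_i\sM_{jl}\approx g_j\sM_{il}.
\]
Differentiating the first relation gives $\sM g\approx-\tilde\psi g$. Contracting the second with $g_i$ then gives $|g|^2\sM\approx-\tilde\psi\,g\otimes g$. It follows that
\[
\sM\approx-\tilde\psi P,\qquad Pg\approx g,\qquad|g|^2P\approx g\otimes g,\qquad|g|^2(P^2-P)\approx0 .
\]
Since $\partial_l(g\otimes g)\approx2g_l\sM$, differentiating the third of these gives $|g|^2\partial_lP\approx2g_l(\tilde\psi P+\sM)\approx0$.

The factor $|g|^2$ can be cancelled. Indeed $|g|^2-\tilde\psi\Delta\tilde\psi\approx1$, so an integration by parts gives
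\[
\|F\|^2=2\fint\bigl(F^2|g|^2+\tilde\psi Fg\cdot\nabla F\bigr)+O\bigl(\sqrt{D_m}\|F\|\bigr)\lesssim\bigl(\|gF\|+\sqrt{D_m}\bigr)\|F\| .
\]
As $\|gF\|^2\le\||g|^2F\|\|F\|$, we find $\|F\|\lesssim\||g|^2F\|+\sqrt{D_m}$. Thus $P^2\approx P$ and $\nabla P\approx0$.

\textbf{Step 2.} Let $\tilde\psi_x$ be the plane waves attached to $\tilde\psi$, and let $v_x=\Psi^{-1}(\tilde\psi_x)=G_m*\sign\tilde\psi_x$. By Step 1 and \eqref{eq:local},
\begin{equation}\label{eq:vx}
\fint\|v(x+\cdot)-v_x\|_{L^2(B_4)}^2\dd x\lesssim D_m .
\end{equation}
The operator $\cos(\frac\pi2|\nabla|)$ is an $L^2$ contraction, has kernel supported in $\overline B_{\pi/2}$, and annihilates $v_x$. So the $L^2(B_1(x))$ norm of $\cos(\frac\pi2|\nabla|)v$ is at most $\|v(x+\cdot)-v_x\|_{L^2(B_4)}$. Averaging in $x$ proves \eqref{eq:rig2}.

Next let $\hat\eta(k)=\hat\eta_0(k)\cos(\pi|k|/2)/(1-|k|^2)$, where $\eta_0$ is a radial mollifier supported in $B_{1/2}$. Then $\eta\in C_c^\infty(B_4)$, $\hat\eta>0$ on $\overline B_2$, and $\eta*(\sign\tilde\psi_x-\frac4\pi\tilde\psi_x)=0$. Since $u=v-m^{-2}\Delta v$, \eqref{eq:vx} and \eqref{eq:local} give $\|\eta*(u-\frac4\pi\tilde\psi)\|\lesssim\sqrt{D_m}$. Therefore $\|\psi-\tilde\psi\|\lesssim\sqrt{D_m}$, and the same holds for all derivatives. This proves \eqref{eq:rig1}. Estimate \eqref{eq:rig3} follows from \eqref{eq:trace} applied to $\omega$, $\psi-\varphi$ and $\nabla\psi-X$, together with $|\varphi|\lesssim|v|$.

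\textbf{Step 3.} Let $Y=X\otimes X$. By \eqref{eq:curl}, $\|\partial_iY_{jl}-\partial_jY_{il}\|\lesssim\sqrt{\Ccal_m}$. Up to errors $O(\sqrt{D_m})$ in $L^2$ we have
\[
2Y=P+\tfrac12\nabla^2(\psi^2),\qquad(\Delta+4)\psi^2=2,\qquad\tr P=1 .
\]
Thus $\sum_{0<|k|\le1}(|\hat P_k-2\hat Y_k|^2+|\tr\hat Y_k|^2)\lesssim D_m$. Every symmetric matrix $S$ satisfies $|S|\lesssim|\tr S|+|k|^{-1}\max_{i,j,l}|k_iS_{jl}-k_jS_{il}|$. Applying this to $\hat Y_k$ gives \eqref{eq:rig4} for the frequencies $|k|\le1$. For $|k|>1$ use $\|\nabla P\|\lesssim\sqrt{D_m}$.
\end{proof}

\subsection{(ii) A second order bound for smooth multipliers}

The interpolation at the odd integers used below is related to the dual certificates of \cite{R1}. Here it yields a two-sided bound, and no positivity is needed.

\begin{proposition}\label{prop:pert}
If $E$ is normalized, then $\int_{B_\pi}R\lesssim\Dcal$ and $|\Lcal(N)|\lesssim\|N\|_*\Dcal$, with dimensional constants.
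\end{proposition}

\begin{proof}
We apply Proposition~\ref{prop:rig} with some $m\in[1,2]$ for which $D_m\le\Dcal$. Testing $u(\cdot+\zeta)-u$ against $\sign(\psi(\cdot+\zeta)-\psi)$ gives
\[
R(\zeta)\le\int_0^1\bint\Bigl(|z|-z\,\sign\bigl[\psi(y+(1-t)\zeta)-\psi(y-t\zeta)\bigr]\Bigr)\dd t,\qquad z=\zeta\cdot\nu(y),
\]
where $y$ is the point of the interface. Let $\omega_*=\omega+|\psi|+|\nabla\psi-\nu|$. By \eqref{eq:local}, $\psi(y+\xi)=\sin(\nu\cdot\xi)+O(\omega_*(y))$ for $|\xi|\le\pi$. For $|\zeta|\le\pi$ the square bracket therefore equals $2\sin\frac z2\cos\frac{(1-2t)z}2+O(\omega_*)$. It has the sign of $z$ unless $|z|(\pi-|1-2t||z|)\lesssim\omega_*$. The integral of $|z|$ over such pairs $(z,t)\in[-\pi,\pi]\times[0,1]$ is $O(\omega_*^2)$. By \eqref{eq:rig3}, $\int_{B_\pi}R\lesssim\Dcal$.

Let $\mathsf c(k)=\cos^2(\pi k/2)$ and $r=d+1$. For odd $l\ge1$ and $i\in\{1,2\}$ put
\[
N_{l,i}(k)=\mathsf c(k)\Bigl[\frac1{(k^2-l^2)^i}+\int_1^2\frac{g(m)\dd m}{\mathsf c(\ii m)(k^2+m^2)}\Bigr],\qquad M_{l,i}(k)=\int_1^2\frac{g(m)\dd m}{k^2+m^2}.
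\]
We choose $g=g_{l,i}$ so that both the square bracket and $M_{l,i}$ are $O(k^{-2r-2})$ at infinity. This prescribes the integrals of $g$ against the functions $m^{2j}$ and $m^{2j}/\cosh^2(\pi m/2)$, $0\le j<r$. These functions are linearly independent on $[1,2]$, so there is a solution with $\|g\|_\infty\lesssim l^{2r}$. Then
\[
|N_{l,i}(k)|+|M_{l,i}(k)|\lesssim l^{4r+2}(1+|k|)^{-2r-2}\qquad\text{for }|\operatorname{Im}k|\le1/2,
\]
and by Cauchy's estimates the first two derivatives obey the same bound on $\R$.

The difference $N_{l,i}-M_{l,i}$ is even and entire of type $\pi$. It is therefore the Fourier transform of a radial function supported in $\overline B_\pi$ and bounded by $O(l^{4r+2})$. Moreover $\Lcal(M_{l,i})=\int_1^2g(m)m^{-2}D_m\dd m$. By \eqref{eq:LR} and the first part of the proof, $|\Lcal(N_{l,i})|\lesssim l^{4r+2}\Dcal$.

Each $N_{l,i}$ has a double zero at every positive odd integer other than $l$. At $l$ we have
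\[
N_{l,1}(l)=0,\qquad N_{l,1}'(l)\asymp l^{-1},\qquad N_{l,2}(l)\asymp l^{-2},\qquad N_{l,2}'(l)=O(l^{-3}).
\]
So if $\|N\|_*\le1$, there are coefficients $|c_{l,i}|\lesssim l^{2-Q}=l^{-4r-4}$ such that $N-\sum c_{l,i}N_{l,i}$ has a double zero at every positive odd integer. By Taylor's formula this remainder is $O(\mathsf c(k)(1+k)^{-4})$, and \eqref{eq:rig2} concludes the proof.
\end{proof}

\subsection{(iii) Comparison at fixed perimeter}

\begin{proposition}\label{prop:basic}
In the setting of Lemma~\ref{lem:split}, let $E_j$ be $L_j$-periodic sets with $\kappa(E_j)=\kappa_j>0$. Let $\mathcal E_j=\Fcal_J(E_j,L_j)-f_J(\kappa_j)$, computed with the kernel $K_j$. There is a dimensional constant $C$ such that, for each $M\ge2$,
\begin{equation}\label{eq:basic1}
2\kappa_j^{-s_j}\mathcal E_j\ge\int_{1/M}^MD_m\,\varpi(\mathrm dm)-(C\eta_M+o(1))\Dcal .
\end{equation}
Moreover, for large $j$, with $R$ computed on $E_j$ itself,
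\begin{equation}\label{eq:basic2}
\mathcal E_j\gtrsim\kappa_j^{s_j}\Dcal+\int_{\{r_j<|\zeta|<1/\kappa_j\}}\frac{R(\zeta)}{|\zeta|^{p_j}}\dd\zeta .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:Fourier}, $2\kappa_j^{-s_j}\mathcal E_j$ is the value of $\Lcal$ on the Fourier transform of $\tilde K_j$, for the normalized set. We use \eqref{eq:LR} for $K_j^{\rm in}$ and Proposition~\ref{prop:pert} for $K_j^{\rm out}$. Since $R(2\zeta)\ge2R(\zeta)$, the integral of $|\zeta|^{1-d}R$ over $\{2^{-i-1}<|\zeta|<2^{-i}\}$ is $O(4^{-i}\Dcal)$. So the negative part of $K_j^{\rm in}$ contributes $o(1)\Dcal$. This gives \eqref{eq:basic1} with the additional term $c_M\int_{\{\kappa_jr_j<|\zeta|<1\}}|\zeta|^{-p_j}R$ on the right. Fixing $M$ large and scaling back gives \eqref{eq:basic2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
If the theorem fails, there are sets $E_j$, not stripes, with $0<\kappa_j\to0$ and $\mathcal E_j\le0$. By \eqref{eq:basic2}, for large $j$ we have $D_m=0$ for some $m$. By \eqref{eq:rig1} and \eqref{eq:wave}, $\varphi=\psi$ is a plane wave. Thus $v=G_m*\sign\psi$ and $u=\sign\psi$, a contradiction.
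\end{proof}

\section{Stability in large boxes}\label{sec:large}

\begin{proposition}\label{prop:large}
Let $d\ge2$. Let $E_j$ be normalized $L_j$-periodic sets with $L_j\to\infty$ and $1\notin\Sigma_{L_j}$. Let $\kappa^-<1<\kappa^+$ be the neighbours of $1$ in $\Sigma_{L_j}$, and set $\eps=(1-\kappa^-)(\kappa^+-1)$. If $\Dcal=O(\eps)$, then along a subsequence
\[
\int_0^\infty\liminf_{j\to\infty}\frac{D_m}\eps\ \varpi(\mathrm dm)>\sB .
\]
\end{proposition}

These hypotheses are in force throughout the section. By \eqref{eq:rig1} they imply $\|\rho\|\lesssim\sqrt\eps$. We proceed as follows.
\begin{enumerate}[label=(\roman*)]
\item From the spectral gap we construct slowly varying functions $\alpha$ and $\beta$, which measure compression and bending, and which cannot both be small.
\item We bound $D_m$ from below in terms of $\alpha$ and $\beta$, with the moduli \eqref{eq:moduli}.
\item We show that the resulting inequality cannot be saturated.
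\end{enumerate}

\subsection{(i) The spectral gap}

Put $\delta=(\kappa^+)^2-(\kappa^-)^2$ and $\vartheta=\eps/\delta^2\le1$. By Legendre's theorem every positive integer congruent to $1$ modulo $4$ is a sum of three squares. So $\delta\lesssim L^{-2}$ if $d\ge3$. Subtracting the largest possible square twice shows that every large $x$ is within $O(x^{1/4})$ of a sum of two squares (cf.\ \cite{BC}). So $\delta\lesssim L^{-3/2}$ if $d=2$. Let
\[
(\sigma,r)=\Bigl(L^{-1+1/d},\frac{2d}{d-2}\Bigr)\quad\text{if }d\ge3,\qquad(\sigma,r)=(L^{-1/4},6)\quad\text{if }d=2 .
\]
In both cases
\begin{equation}\label{eq:sigma}
\sigma\to0,\qquad L\delta/\sigma\to0,\qquad\sigma^2L^2(L\delta)^{r-2}\to0 .
\end{equation}
By the Sobolev--Poincar\'e inequality there is a unit vector $e$, one of the $e_x$, such that
\[
\gamma:=|P-e\otimes e|+|\rho|\qquad\text{satisfies}\qquad\|\gamma\|_{L^r}\lesssim L\sqrt\eps .
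\]

Let $\chi(k)=\chi_0((k-e)/\sigma)$, $z(k)=(|k|^2-1)/2$, and $\lambda=4\sum_k\chi(k)|\hat\psi_k|^2\delta_k$, where $\delta_k$ is the Dirac mass at $k$. By Proposition~\ref{prop:pert},
\[
\sum_k|\hat\psi_k|^2=\tfrac12+O(\eps),\qquad\sum_kz|\hat\psi_k|^2=O(\eps),\qquad\sum_kz^2|\hat\psi_k|^2=O(\eps).
\]
By \eqref{eq:Theta}, $|\nabla\psi\wedge e|\lesssim\gamma$. Since $|k\wedge e|^2+z^2\gtrsim\sigma^2$ outside $B_\sigma(e)\cup B_\sigma(-e)$, we get
\begin{equation}\label{eq:outside}
\sum_k\bigl(1-\chi(k)-\chi(-k)\bigr)|\hat\psi_k|^2\lesssim L^2\eps/\sigma^2=o(\vartheta).
\end{equation}
Hence $\lambda$ has mass $1+o(1)$, and by Cauchy--Schwarz $\int z\dd\lambda=o(\eps/\delta)$.

Let $z^\pm=((\kappa^\pm)^2-1)/2$. Then $z^+-z^-=\delta/2$ and $-z^-z^+=(1+o(1))\eps$. No lattice point has $z\in(z^-,z^+)$. As in Temple's inequality \cite{T}, we obtain
\begin{equation}\label{eq:Temple}
0\le\Tcal:=\int(z-z^-)(z-z^+)\dd\lambda=I-\eps+o(\eps),\qquad I:=\int z^2\dd\lambda .
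\end{equation}

Let $\Xi=-\chi(-\ii\nabla)(\Delta\psi+\psi)$. Then
\[
\|\Xi\|^2\le I=-\fint(\Delta\psi+\psi)\re\Xi=O(\eps),\qquad\|\nabla\Xi-\ii e\,\Xi\|\lesssim\sigma\sqrt\eps .
\]
The multiplier $(|k|^2-1)\chi(k)$ has a kernel with $L^1$ norm $O(\sigma)$, so $\|\Xi\|_\infty\lesssim\sigma$. For every $t>0$, Chebyshev's inequality gives $\|\gamma\Xi\|^2\lesssim t^2\eps+\sigma^2t^{-r}(L\sqrt\eps)^r$. By \eqref{eq:sigma}, $\|\gamma\Xi\|=o(\sqrt\eps)$.

Define real functions $\alpha,\beta$ by $\alpha+\ii\beta=\overline{\Theta_e}\,\Xi$. By \eqref{eq:Theta},
\begin{equation}\label{eq:slow}
\|\alpha\|_\infty\lesssim\sigma,\qquad\|\alpha\|\lesssim\sqrt\eps,\qquad\|\nabla\alpha\|+\|\gamma\alpha\|=o(\sqrt\eps),
\end{equation}
and the same holds for $\beta$. Put
\[
I_\alpha=-\fint(\Delta\psi+\psi)\,\alpha\psi,\qquad I_\beta=-\fint(\Delta\psi+\psi)\,\beta\,\partial_e\psi .
\]
Since $\alpha\psi+\beta\partial_e\psi=|\Theta_e|^2\re\Xi$ and $|\Theta_e|^2=1+O(\gamma)$,
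\begin{equation}\label{eq:Isplit}
I=I_\alpha+I_\beta+o(\eps),\qquad\|\alpha\|^2+\|\beta\|^2\le I+o(\eps).
\end{equation}
None of these objects depends on $m$.

\subsection{(ii) The cost of compression and bending}

\begin{lemma}\label{lem:sharp}
Fix $m>0$ and suppose that $D_m=O(\eps)$. There is $c_1=c_1(m)>0$ such that, for all $t_1,t_2\in\R$,
\[
D_m\ge c_1\Ccal_m+2t_1I_\alpha-\frac{t_1^2\|\alpha\|^2}{\sB_m}+2t_2I_\beta-\frac{t_2^2\|\beta\|^2}{\sS_m}-o(\eps).
\]
\end{lemma}

\begin{proof}
In this proof $\simeq$ denotes equality up to $o(\eps)$. By \eqref{eq:slow}, the mean of $\alpha$ or $\beta$ times a function which is $O(\eps)$ in $L^1$ is negligible. The set $\{q>q_1\}$ has relative volume $O(\eps)$ by \eqref{eq:coer}, so it can be ignored in the terms containing $\alpha$ or $\beta$.

\textbf{Step 1: equidistribution of the phase.} Let $g$ be smooth and odd. By \eqref{eq:coer}, \eqref{eq:trace}, \eqref{eq:div} and \eqref{eq:slow},
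\[
g(\pi/2)\bint\alpha^2\simeq\bint\alpha^2g(\theta)\,n\cdot\nu=-\fint u\dive(\alpha^2g(\theta)n)\simeq\fint\alpha^2g'(\theta).
\]
We take first $g(\theta)=\theta$, and then approximate uniformly by even polynomials $g'$. For every bounded $F$ which is continuous in the range $q\le q_1$, this gives
\begin{equation}\label{eq:equi}
\bint\alpha^2\simeq\frac2\pi\|\alpha\|^2,\qquad\fint\alpha^2F(\theta)\simeq\|\alpha\|^2\,\frac2\pi\int_0^{\pi/2}F\dd\theta .
\end{equation}
The same holds for $\beta$. By \eqref{eq:rig1} and \eqref{eq:slow}, $\|\beta\,X\wedge e\|=o(\sqrt\eps)$. By \eqref{eq:equi}, the set $\{|\sin\theta|<t\}$ contributes at most $O(t\eps)+o(\eps)$ to $\|\beta\|^2$. Therefore
\begin{equation}\label{eq:align}
\|\beta\,n\wedge e\|=o(\sqrt\eps).
\end{equation}

\textbf{Step 2: formulas for $I_\alpha$ and $I_\beta$.} By \eqref{eq:grad} and \eqref{eq:div}, $-\dive X-U=r_0$ and $\nabla U-X=r_1+\cos\theta\,\nabla u$, where
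\begin{align*}
r_0&=u\cos\theta\Bigl(\frac wW-1\Bigr)-(\sin\theta-\mu\cos\theta)H,\\
r_1&=\sin\theta\Bigl[\Bigl(\frac wW-1\Bigr)n+u\mu T\Bigr].
\end{align*}
Both are $O(\sqrt\eps)$ in $L^2$. Let $(\xi,Y)$ be either $\alpha(\psi,\nabla\psi)$ or $\beta(\partial_e\psi,-\psi e)$. By \eqref{eq:slow} and \eqref{eq:Theta}, $\nabla\xi-Y$ and $\dive Y+\xi$ are $o(\sqrt\eps)$ in $L^2$. Hence
\begin{align*}
-\fint(\Delta\psi+\psi)\xi&=\fint\bigl[\nabla\psi\cdot(\nabla\xi-Y)-\psi(\dive Y+\xi)\bigr]\\
&\simeq\fint\bigl[X\cdot(\nabla\xi-Y)-U(\dive Y+\xi)\bigr]\\
&=\fint(r_0\xi+r_1\cdot Y)+\bint\cos\theta\;Y\cdot\nu .
\end{align*}
In the last line we may replace $(\psi,\nabla\psi)$ by $(U,X)$ in the volume term and by $(0,\nu)$ in the surface term. This is justified by \eqref{eq:rig1}, \eqref{eq:rig3} and $\bint\cos^2\theta=O(\eps)$. The result is
\begin{align}
I_\alpha&\simeq\fint\alpha\Bigl[\frac wW-1+(\mu-\sin\theta\cos\theta)uH\Bigr]+\bint\alpha\cos\theta,\label{eq:Ia}\\
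I_\beta&\simeq\fint\beta\bigl[-(n\cdot e)H\sin^2\theta+\mu\sin\theta\cos\theta\;b\cdot e\bigr]\simeq-\fint\beta\,(n\cdot e)H\sin^2\theta .\label{eq:Ib}
\end{align}
In the last step we used $|b\cdot e|\le|b||n\wedge e|$ and \eqref{eq:align}.

\textbf{Step 3: compression.} Let $g$ be smooth and even, with $g=O(\theta^4)$. By \eqref{eq:null},
\[
\dive(g(\theta)T)=-g'uH+O\bigl(q^3|H||w-W|+q^4|\nabla n|^2\bigr).
\]
Testing with $\alpha$ gives $\fint\alpha\,g'(\theta)uH\simeq0$. We choose $g'=\mu-\sin\theta\cos\theta-\Gamma'/(2mW)$, with $\Gamma'$ as in \eqref{eq:Lambda}. This function is odd and $O(\theta^3)$. Then \eqref{eq:Ia} becomes
\[
I_\alpha\simeq\fint\frac{\alpha Z}W+\bint\alpha\cos\theta .
\]
We have $\cos\theta=(q_0-q)/m+O(|q-q_0|^2)$ and $\Phi(q_0)-\Phi(q)=q_0(q-q_0)^2+O(|q-q_0|^3)$. The last difference is also $\gtrsim(q-q_0)^2$ on $[0,1]$. Therefore, uniformly in $q$,
\[
2t\cos\theta\le\frac{\Phi(q_0)-\Phi(q)}m+\frac{t^2}{mq_0}+O(|t|^3)\qquad\text{as }t\to0 .
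\]
We use this with $t=t_1\alpha$, together with $2t_1\alpha Z/W\le Z^2+t_1^2\alpha^2/W^2$ and \eqref{eq:equi}. Since
\[
\frac2\pi\int_0^{\pi/2}\frac{\mathrm d\theta}{W^2}+\frac2{\pi mq_0}=\frac{q_0}{ac^2}+\frac1{aq_0}=\frac1{\sB_m},
\]
we obtain
\begin{equation}\label{eq:comp}
2t_1I_\alpha\le\fint Z^2+\frac1m\bint\bigl(\Phi(q_0)-\Phi(q)\bigr)+\frac{t_1^2\|\alpha\|^2}{\sB_m}+o(\eps).
\end{equation}

\textbf{Step 4: bending.} Let $F$ be smooth and odd, and put $g(\theta)=q^5F(1-W)$. By \eqref{eq:null} and $uF(v)=F(1-w)$,
\[
\dive\bigl((n\cdot e)\,q^5F(v)\,T\bigr)=-(n\cdot e)Hg'(\theta)+O\bigl(q^4|H||w-W|+q^5|\nabla n|^2\bigr).
\]
Hence $\fint\beta(n\cdot e)Hg'(\theta)\simeq0$. On $(0,\pi/2)$ the function $g$ can be any element of $C_c^\infty(0,\pi/2)$. The derivatives of these elements are dense among the functions in $L^2((0,\pi/2),q^{-4}\mathrm d\theta)$ with zero integral in $\mathrm d\theta$. One such function is $g_0=\sin^2\theta-\Lambda/(2\bar\Lambda)$. By Cauchy--Schwarz and \eqref{eq:equi},
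\[
\Bigl(\fint|\beta H||g_0-g'|\Bigr)^2\lesssim\eps^2\int_0^{\pi/2}\frac{|g_0-g'|^2}{q^4}\dd\theta+o(\eps^2).
\]
So we may replace $\sin^2\theta$ by $\Lambda/(2\bar\Lambda)$ in \eqref{eq:Ib}. Young's inequality and \eqref{eq:equi} now give
\begin{equation}\label{eq:bend}
2t_2I_\beta\le\fint\frac{\Lambda H^2}{m^2}+\frac{t_2^2m^2}{4\bar\Lambda^2}\fint\beta^2\Lambda+o(\eps)=\fint\frac{\Lambda H^2}{m^2}+\frac{t_2^2\|\beta\|^2}{\sS_m}+o(\eps).
\end{equation}
Add \eqref{eq:comp} and \eqref{eq:bend}, and compare with \eqref{eq:cal}. The term $\fint(\Gamma|A|^2+q\Gamma'|b|^2)\gtrsim\Ccal_m$ has not been used, and the lemma follows.
\end{proof}

\subsection{(iii) Strictness}

\begin{lemma}\label{lem:strict}
Fix $m>0$ and suppose that $D_m=O(\eps)$. Then $\liminf_j(\Tcal+\Ccal_m)/\eps>0$.
\end{lemma}

\begin{proof}
Suppose that $\Tcal+\Ccal_m=o(\eps)$ along a subsequence.

\textbf{Step 1: the spectrum sits on both edges of the gap.} Let $\Acal^\pm$ be the set of lattice points with $0\le\pm(|k|^2-(\kappa^\pm)^2)\le\delta/10$. Let $\psi'$ be the part of $\psi$ with frequencies in $\Acal^-\cup\Acal^+$. By \eqref{eq:outside} and the definition of $\Tcal$, $\|\psi-\psi'\|^2=o(\vartheta)$.

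Let $\bar z$ be $z$ truncated to $[z^-,z^+]$. Then $\int|z-\bar z|\dd\lambda\le2\Tcal/\delta$, so $\int\bar z\dd\lambda=o(\eps/\delta)$. On the lattice $\bar z$ takes only the values $z^-<0<z^+$, and $|z^\pm|\gtrsim\eps/\delta$. So each value is taken on a set of $\lambda$-measure $\gtrsim\vartheta$. Thus
\begin{equation}\label{eq:both}
\sum_{k\in\Acal^-}|\hat\psi_k|^2\gtrsim\vartheta,\qquad\sum_{k\in\Acal^+}|\hat\psi_k|^2\gtrsim\vartheta .
\end{equation}

\textbf{Step 2: separation.} We claim that for $k\in\Acal^-$ the ball $B_{\sqrt\delta/20}(k)$ contains at most one point of each of $\Acal^-$ and $\Acal^+$. Otherwise let $k'\ne k''$ be two such points in the same set, labelled so that $l=k'-k''$ satisfies $l\cdot k\ge0$. Then $|l|\le\sqrt\delta/10$ and
\[
2\,l\cdot k=|k'|^2-|k''|^2-l\cdot(k'+k''-2k)\le0.11\,\delta .
\]
Let $i\ge0$ be the largest integer with $|k+il|\le\kappa^-$. Then $i|l|\le\sqrt{\delta/10}$, and $|k+(i+1)l|\ge\kappa^+$ because this is a lattice point. Hence $\delta\le2\,l\cdot k+(2i+1)|l|^2<\delta$, which is absurd.

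\textbf{Step 3: localization in frequency.} Let $\varrho=\sqrt\delta/400$. For $k\in\Acal^-$ let $\chi_k=\chi_0((\cdot-k)/\varrho_k)$. By Step 2 we can choose $\varrho_k\in\{\varrho,4\varrho\}$ so that $\chi_k$ takes only the values $0$ and $1$ on $\Acal^-\cup\Acal^+$. The supports of the $\chi_k$ are disjoint. We have
\[
F_k:=2\chi_k(-\ii\nabla)\psi'=2\chi_k^2(-\ii\nabla)\psi'=\mathsf a_ke^{\ii k\cdot x}+\mathsf b_ke^{\ii k'\cdot x},
\]
where $\mathsf a_k=2\hat\psi_k$, and either $\mathsf b_k=0$ or $k'\in\Acal^+$.

For $i=1,2$ the functions $(1-\varrho^2\Delta)^{d+2}\chi_k^i$ have disjoint supports and squared $L^2$ norms $O(\varrho^d)$. By Plancherel's theorem and Bessel's inequality, every bounded $g$ satisfies
\[
\sum_k|\chi_k^i(-\ii\nabla)g(0)|^2\lesssim\varrho^d\int_{\R^d}\frac{|g(y)|^2\dd y}{(1+\varrho^2|y|^2)^{2d+4}} .
\]
We apply this to $g_x(y)=\psi'(x+y)-\psi_x(y)$. By \eqref{eq:wave} and \eqref{eq:rig4},
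\[
\fint|g_x(y)|^2\dd x\lesssim o(\vartheta)+(1+|y|^2)\eps+|y|^4\Ccal_m\le o(\vartheta)(1+\varrho^2|y|^2)^2 .
\]
Let $\mathsf s_k(x)=\chi_k(e_x)+\chi_k(-e_x)$. At most one of the two terms is nonzero. With the corresponding choice of sign we obtain
\begin{equation}\label{eq:wft}
\sum_{k\in\Acal^-}\fint\bigl|F_k(x)-\mathsf s_k(x)^ie^{\pm\ii t_x}\bigr|^2\dd x=o(\vartheta),\qquad i=1,2 .
\end{equation}

\textbf{Step 4: conclusion.} By \eqref{eq:wft}, $|F_k|$ is close to both $\mathsf s_k$ and $\mathsf s_k^2$. The $F_k$ are uniformly bounded, so $\sum_k\|F_k(1-|F_k|^2)\|^2=o(\vartheta)$. The Fourier coefficients of $F_k(1-|F_k|^2)$ at $k$, $2k-k'$ and $2k'-k$ are $\mathsf a_k(1-|\mathsf a_k|^2-2|\mathsf b_k|^2)$, $-\mathsf a_k^2\overline{\mathsf b_k}$ and $-\mathsf b_k^2\overline{\mathsf a_k}$. Therefore
\[
\sum_k\bigl[|\mathsf a_k|^2(1-|\mathsf a_k|^2)^2+|\mathsf a_k|^4|\mathsf b_k|^2\bigr]=o(\vartheta).
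\]
By the first bound in \eqref{eq:both}, some $k$ has $|\mathsf a_k|^2\ge1/2$. For this $k$ we get $|\mathsf b_k|^2=o(\vartheta)$, so $|F_k|\ge1/2$ everywhere. Hence $\|1-|F_k|\|^2=o(\vartheta)$ and $\|1-\mathsf s_k\|^2=o(\vartheta)$. By \eqref{eq:wft} and the bound on $g_x(0)$, $\|\psi'-\re F_k\|^2=o(\vartheta)$. This contradicts the second bound in \eqref{eq:both}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Pass to a subsequence along which $\eps^{-1}(I_\alpha,I_\beta,\|\alpha\|^2,\|\beta\|^2)$ converges to some $(i_1,i_2,n_1,n_2)$. By \eqref{eq:Temple} and \eqref{eq:Isplit}, $i_1+i_2\ge\max\{1,n_1+n_2\}$. If $i_1+i_2=1$, then $\Tcal=o(\eps)$.

By Lemma~\ref{lem:moduli} there is a measurable function $0\le\sS'_m\le\sS_m$ with $\int\sS'_m\,\varpi(\mathrm dm)=\sB$. We claim that for every $m$
\[
\liminf_j D_m/\eps\ge\sB_m(2i_1-n_1)+\sS'_m(2i_2-n_2),
\]
with strict inequality if $i_1+i_2=1$. This is clear if the left-hand side is infinite. Otherwise take a subsequence realizing it, and apply Lemma~\ref{lem:sharp} with $(t_1,t_2)=(\sB_m,\sS'_m)$ together with Lemma~\ref{lem:strict}.

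The integral of the right-hand side is $\sB(2i_1+2i_2-n_1-n_2)\ge\sB(i_1+i_2)$. So the conclusion holds both when $i_1+i_2>1$ and when $i_1+i_2=1$.
\end{proof}

\section{Stability in bounded boxes}\label{sec:small}

In this section $d\ge2$ and $L=1$. Following \cite{DR}, we use the fact that for $p\ge d+3$ the small scales make bending infinitely expensive.

\begin{proposition}\label{prop:small}
Let $p_j\to p\ge d+3$ and $r_j\to0$. There is no sequence of $1$-periodic sets with bounded wave numbers $\kappa_j$ such that $\eps:=\dist(\kappa_j,\Sigma_1)>0$ and
\begin{equation}\label{eq:smallhyp}
\kappa_j^{p_j-d}\Dcal+\int_{\{r_j<|\zeta|<1/\kappa_j\}}\frac{R(\zeta)}{|\zeta|^{p_j}}\dd\zeta=O(\eps).
\end{equation}
\end{proposition}

For $y\in\partial^*E$ and $t>0$ let $\Omega_t(y)=t^{-d}\int_{B_t}|u(y+\zeta)-\sign(\nu(y)\cdot\zeta)|\dd\zeta$. Let $\nu_t=c_0t\nabla(\eta_t*u)$, where $\eta_t$ is a radial mollifier supported in $B_t$. The constant $c_0$ is chosen so that $\nu_t=\nu$ on the boundary of a half-space. There we also have $\nabla\nu_t=0$, by symmetry. Hence for a general set
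\begin{equation}\label{eq:nut}
|\nu_t-\nu|+t|\nabla\nu_t|\lesssim\Omega_t\qquad\text{on }\partial^*E .
\end{equation}
Put $\Kcal_t=\bint(|\nu_t-\nu|^2+|\nabla\nu_t|^2)$. Since $\nabla u$ is curl free,
\begin{equation}\label{eq:closed}
\bint\nu\wedge\nabla g=0\qquad\text{for all periodic }g\in C^1 .
\end{equation}
Part (i) of the next lemma is a version of the nonlocal curvature bounds of \cite{DR}.

\begin{lemma}\label{lem:curv}
\begin{enumerate}[label=(\roman*)]
\item $\bint\Omega_t^2\lesssim t^{-d-1}\int_{\{t<|\zeta|<2t\}}R$.
\item If $0\le f\le1$ is $C^1$ and $\mathsf m=\bint\chi_{\{f>0\}}$ is below a dimensional constant, then $\bint f\lesssim\mathsf m^{1/d}\bint|\nabla f|+\Kcal_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $R$ is Lipschitz, and for almost every $\zeta$
\[
\zeta\cdot\nabla R(\zeta)=\bint|\zeta\cdot\nu|\,\bigl|u(y+\zeta)-\sign(\nu\cdot\zeta)\bigr| .
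\]
Integrate against $\chi_0(\zeta/t)$. After an integration by parts, the left-hand side is $\lesssim\int_{\{t<|\zeta|<2t\}}R$, because $R\ge0$. The right-hand side is $\gtrsim t^{d+1}\bint\Omega_t^2$. Indeed, the integral of $|\zeta\cdot\nu|$ over a subset of $B_t$ of volume $\Omega t^d$ is $\gtrsim\Omega^2t^{d+1}$.

(ii) Let $g\in C^1$ vanish where $f$ does. Let $s(x')$ be the integral of $g\,\partial_du$ along the closed line over $x'\in\R^{d-1}/\Z^{d-1}$. By \eqref{eq:closed}, the total variation of $s$ is $\lesssim\bint|\nabla g|$. Moreover $|\{s\ne0\}|\le\mathsf m/2$. The Sobolev inequality gives $|\bint g\,\nu_d|\lesssim\mathsf m^{1/d}\bint|\nabla g|$, and the same holds for the other coordinates. We take for $g$ the components of $f\nu_t$ and use $1\le2\nu_t\cdot\nu+|\nu_t-\nu|^2$. This yields
\[
\bint f\lesssim\mathsf m^{1/d}\bint\bigl(|\nabla f|+f+|\nabla\nu_t|^2\bigr)+\Kcal_t ,
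\]
and the term $f$ on the right can be absorbed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Suppose that such a sequence exists, and fix $t_0\le1$ with $2t_0\le1/\kappa_j$ for all $j$. The sum of $t^{d+3-p_j}$ over dyadic $t\in(r_j,t_0)$ tends to infinity. By \eqref{eq:smallhyp}, \eqref{eq:nut} and Lemma~\ref{lem:curv}(i), there are scales $t=t_j$ with
\begin{equation}\label{eq:Ksmall}
\Kcal_t=o(\eps).
\end{equation}
We may assume that $\kappa_j\to\kappa_\infty$ and that $E_j\to E_\infty$ in $L^1$. If $\kappa_\infty=0$, then $\eps=\kappa_j$, and Lemma~\ref{lem:curv}(ii) with $f=1$ contradicts \eqref{eq:Ksmall}. So $\kappa_\infty>0$.

\textbf{Step 1: $\eps\to0$.} This is in substance the periodic case of the rigidity theorem of \cite{DR}. We give a short proof. Let $R_\infty$ be the translation defect of $E_\infty$. The spherical means of $R$ converge to those of $R_\infty$ plus a positive multiple of $(\kappa_\infty-\kappa(E_\infty))|\zeta|\ge0$. By \eqref{eq:smallhyp} and Fatou's lemma, $\kappa(E_\infty)=\kappa_\infty$ and $\int_{B_{t_0}}|\zeta|^{-d-3}R_\infty<\infty$. In the rest of this step all objects refer to $E_\infty$. By Lemma~\ref{lem:curv}(i), $\bint\Omega_t^2=o(t^2)$ as $t\to0$.

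Apply \eqref{eq:closed} to $g(y)=\phi(y,\nu_t(y))$, with $\phi$ smooth, and let $t\to0$. We get $\bint\nu\wedge\nabla_y\phi(y,\nu)=0$. So the image of $|\nabla u|$ under $y\mapsto(y,\nu(y))$ is invariant under the maps $(y,\nu)\mapsto(y+S\nu,\nu)$, for every antisymmetric matrix $S$. By Fubini's theorem, for almost every $y\in\partial^*E_\infty$, almost all of the hyperplane $y+\nu(y)^\perp$ lies in $\partial^*E_\infty$.

Up to a null set, the reduced boundary is therefore a locally finite union of hyperplanes. If two of them crossed, we would have $\Omega_t\gtrsim1$ on a portion of area $\gtrsim t$, which is excluded. So $u$ is a $2\pi$-periodic function of $k\cdot x$ for some $k\in2\pi\Z^d$. If it has $2l$ jumps per period, then $\kappa_\infty=l|k|\in\Sigma_1$. Hence $\eps\to0$.

\textbf{Step 2: closeness to stripes.} We return to $E_j$. Now $\Dcal=O(\eps)\to0$. The periods of the normalized sets are bounded above and below, so $\psi$ is a trigonometric polynomial of bounded degree. By \eqref{eq:rig1}, $|P-e\otimes e|+|\rho|\lesssim\sqrt\eps$ uniformly, for some unit vector $e$. By \eqref{eq:Theta}, $\Theta_e$ is within $O(\sqrt\eps)$ in $C^1$ of a single Fourier mode of modulus one, with frequency $e+O(\sqrt\eps)$.

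We scale back and use \eqref{eq:rig3}. There is a function $z=k\cdot x+\text{const}$, with $k\in2\pi\Z^d\setminus\{0\}$ fixed along a subsequence, such that for $e=k/|k|$
\begin{equation}\label{eq:excess}
\bint\bigl(\sin^2z+|\nu-e\cos z|^2\bigr)=O(\eps),\qquad\fint u\sin z\to\frac2\pi=\fint|\sin z| .
\end{equation}
In particular $u-\sign\sin z\to0$ in $L^1$.

\textbf{Step 3: from $O(\eps)$ to $o(\eps)$.} Apply Lemma~\ref{lem:curv}(ii) to $f=F(\sin^2z+|\nu_t-e\cos z|^2)$, where $F$ is smooth and monotone, $F=0$ near $0$ and $F=1$ on $[1/100,\infty)$. By \eqref{eq:Ksmall} and \eqref{eq:excess}, $\mathsf m$ and $\bint|\nabla f|$ are $O(\eps)$. Hence $\bint f=o(\eps)$. So, outside a set of $|\nabla u|$-measure $o(\eps)$,
\begin{equation}\label{eq:good}
|\sin z|\le1/10,\qquad|\nu-e\cos z|\le1/5 .
\end{equation}
Let a prime denote the projection on $e^\perp$. As in the classical tilt estimate, apply \eqref{eq:closed} to the components of $\sin(2z)\nu_t'$. This gives
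\[
2|k|\bint\cos(2z)\,\nu_t'\cdot\nu'=O\Bigl(\bint|\sin2z||\nabla\nu_t|\Bigr)=o(\eps).
\]
With \eqref{eq:Ksmall}--\eqref{eq:good} we conclude that $\bint|\nu'|^2=o(\eps)$.

Let $g$ be smooth and $2\pi$-periodic, with $g(z)=\sign\cos z$ where $|\sin z|\le1/2$. By \eqref{eq:good} and the last estimate,
\[
\frac{2\kappa_j}\pi=\bint g(z)\,\nu\cdot e+o(\eps)=-|k|\fint u\,\frac{\mathrm dg}{\mathrm dz}+o(\eps).
\]
On each component of $\{|\sin z|>1/10\}$ the measure $|\nabla u|$ has mass $o(\eps)$. By the Poincar\'e inequality and Step 2, $u=\sign\sin z$ there, outside a set of volume $o(\eps)$. So the right-hand side equals $2|k|/\pi+o(\eps)$. Thus $\eps\le|\kappa_j-|k||=o(\eps)$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Minimizers exist by compactness in $BV$, since $K\in L^1$. Their energy is at most $\min_{\Sigma_L}f_J\le0$. It suffices to show that every minimizer consists of stripes.

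By Lemma~\ref{lem:convex} we can decrease the constant $\kappa_0$ of Theorem~\ref{thm:fixed} so that $f_J$ is strictly convex on $[0,2\kappa_0]$. By Lemma~\ref{lem:apriori}, for $J$ close to $J_c$ every nontrivial set with nonpositive energy has $\kappa(E)\le\kappa_0$ and $2\pi/L\le\kappa_0$. For stripes, $\fint|\chi_E(\cdot+\zeta)-\chi_E|\le\frac\kappa\pi|\zeta\cdot\nu|$, with equality when $|\zeta|\le\pi/\kappa$. So $f_J(\kappa)/\kappa\to(J-J_c)/\pi<0$ as $\kappa\to0$. Hence $f_J$ has a unique minimum point $\kappa^*\in(0,\kappa_0]$. If $p>d+1$, the relation $(J_c-J)/\pi=\int_0^{\kappa^*}f_J''$ gives the order of $h^*$ stated in the Introduction.

Suppose that $E$ is a minimizer which does not consist of stripes, and let $\kappa=\kappa(E)$. By Theorem~\ref{thm:fixed},
\[
f_J(\kappa)<\Fcal_J(E,L)\le\min_{\Sigma_L}f_J .
\]
So $\kappa\notin\Sigma_L$, which is impossible if $d=1$. Let $\kappa^-<\kappa<\kappa^+$ be the neighbours of $\kappa$ in $\Sigma_L$. They satisfy $\kappa^+-\kappa^-\le2\pi/L$. By convexity $\kappa^*\in(\kappa^-,\kappa^+)$, which is impossible in case (b). Moreover $\Fcal_J(E,L)$ is at most the value at $\kappa$ of the chord of $f_J$ over $[\kappa^-,\kappa^+]$. Thus
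\begin{equation}\label{eq:chord}
\Fcal_J(E,L)-f_J(\kappa)\le\tfrac12(\kappa-\kappa^-)(\kappa^+-\kappa)\sup_{(\kappa^-,\kappa^+)}f_J'' .
\end{equation}

Now let $d\ge2$ and assume that the theorem fails in case (a), (c) or (d). Then there are a kernel sequence $(K_j,p_j)$ and minimizers $E_j$ as above. By Lemma~\ref{lem:apriori} we can choose them with $\kappa_j\to0$ and $L_j\to\infty$. In case (a) we may assume $L_j\kappa_j^*\to\infty$, and hence $L_j\kappa_j\to\infty$. In case (c) we have $p_j=p\ge d+3$. In case (d), given (c), we may take $p_j\uparrow d+3$. After passing to a subsequence, one of two alternatives holds.

\textbf{Case 1: $L_j\kappa_j\to\infty$.} Let $\eps=(1-\kappa^-/\kappa_j)(\kappa^+/\kappa_j-1)$. Since $\kappa^\pm/\kappa_j\to1$, \eqref{eq:chord} and Lemma~\ref{lem:convex} give
\[
2\kappa_j^{-s_j}\mathcal E_j\le(\sB+o(1))\,\eps .
\]
By \eqref{eq:basic2}, $\Dcal=O(\eps)$. So Proposition~\ref{prop:large} applies to the normalized sets, and we pass to the subsequence it provides. By \eqref{eq:basic1} and Fatou's lemma,
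\[
\int_{1/M}^M\liminf_j\frac{D_m}\eps\ \varpi(\mathrm dm)\le\sB+O(\eta_M).
\]
Letting $M\to\infty$ contradicts Proposition~\ref{prop:large}.

\textbf{Case 2: $L_j\kappa_j$ is bounded and $p\ge d+3$.} Here $\kappa^+\lesssim1/L_j$, and $s_j\ge2$ for large $j$. By Lemma~\ref{lem:convex}, the supremum in \eqref{eq:chord} is $O(L_j^{2-s_j})$. So $L_j^{s_j}\mathcal E_j\lesssim\dist(L_j\kappa_j,\Sigma_1)$. Apply \eqref{eq:basic2} with $r_j=L_j^{1/2}$. Then the sets $E_j/L_j$ satisfy \eqref{eq:smallhyp}, with inner radius $L_j^{-1/2}$. This contradicts Proposition~\ref{prop:small} and completes the proof. \qed

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:moduli}]
Integrating \eqref{eq:Lambda} gives $\bar\Lambda=c^2\mathsf N(a)/a$, where
\[
\mathsf N(a)=\frac{\sinh a\cosh a-a}8+\frac{a^3}6-\frac{a^2\tanh a}4 .
\]
Hence $\sS_m/\sB_m=\pi^2\mathsf N(a)/(a^4\tanh a)$. We claim that
\[
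\mathsf N(a)\cosh a\ge\Bigl(\frac{a^4}{10}+\frac{a^6}{630}\Bigr)\sinh a .
\]
Both sides are odd entire functions. Write $(l)_i=l(l-1)\cdots(l-i+1)$. For odd $l$, the coefficients of $a^l/l!$ on the two sides are
\[
\frac{3^l+1}{32}-\frac l8-\frac{(l)_2}4+\frac{(l)_3}6\qquad\text{and}\qquad\frac{(l)_4}{10}+\frac{(l)_6}{630}.
\]
For $l=1,3,5,7$ both are equal to $0,0,12,92$. For $l\ge9$ the first is at least $3^l/32$, which exceeds $615$ at $l=9$. The second equals $398.4$ at $l=9$, and grows by a factor smaller than $9$ when $l$ increases by $2$. This proves the claim, and so
\[
\frac{\sS_m}{\sB_m}\ge\pi^2\Bigl(\frac1{10}+\frac{a^2}{630}\Bigr).
\]
The measure $\sB_m\,\varpi(\mathrm dm)$ is proportional to $a^{p-d}\tanh a\,\cosh^{-2}a\dd a$. By Chebyshev's integral inequality, the mean of $a^2$ for this measure increases with $p$. At $p=d$ it equals $2\log2$. Therefore
\[
\frac1\sB\int_0^\infty\sS_m\,\varpi(\mathrm dm)\ge\pi^2\Bigl(\frac1{10}+\frac{\log2}{315}\Bigr)>1.008 .\qedhere
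\]
\end{proof}

\end{document}
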